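\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\reg}{_{\mathrm{reg}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tX}{\widetilde X}
\newcommand{\tw}{\widetilde\omega}
\newcommand{\hw}{\widehat\omega}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cI}{\mathcal I}
\title{A Kawamata--Viehweg vanishing theorem without nefness\\ on compact K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

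\begin{document}
\maketitle

\noindent\textbf{Abstract.} Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and let $L$ be a line bundle with $L^k\cdot\omega^{n-k}>0$. We show that $H^q(X,K_X+L)=0$ for $q>n-k$, provided $L^j\cdot\omega^{\dim V-j}\cdot V\ge0$ for all subvarieties $V$ and all $j\le k-\codim V$. The bundle $L$ need not be nef, or even pseudo-effective. The theorem extends to singular spaces and to multiplier ideals. Its proof rests on a Nakai--Moishezon criterion for $k$-positive classes, which we derive from a complex Hessian equation on the product of $X$ with a torus.

\section{Introduction}

The aim of this paper is to prove a vanishing theorem of Kawamata--Viehweg type whose positivity hypotheses are numerical and involve only subvarieties of small codimension.

\begin{theorem}\label{main}
Let $(X,\omega)$ be a connected normal compact K\"ahler space of dimension $n$, let $L$ be a line bundle on $X$, and let $1\le k\le n$. Suppose that
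\begin{itemize}
\item[\rm(a)] $L^j\cdot\omega^{\dim V-j}\cdot V\ge0$ for every irreducible analytic subset $V\subset X$, including $V=X$, and for $1\le j\le k-\codim V$;
\item[\rm(b)] $L^k\cdot\omega^{n-k}>0$;
\item[\rm(c)] $X$ has rational singularities outside an analytic subset of codimension $\ge k$.
\end{itemize}
Then
\[
H^q(X,K_X+L)=0\qquad\text{for } q\ge n-k+1 .
\]
Without {\rm(c)}, the same holds with $K_X$ replaced by $\pi_*K_{\tX}$, where $\pi:\tX\to X$ is a desingularization.
\end{theorem}

Condition (c) is automatic if $X$ is smooth or if $k\le2$. Thus for $k=2$ the hypotheses are just
\[
L\cdot\omega^{n-1}\ge0,\qquad L^2\cdot\omega^{n-2}>0,\qquad L\cdot D\cdot\omega^{n-2}\ge0\ \text{ for all prime divisors } D.
\]
If $L$ is nef, then (a) always holds, and (b) says that $k$ is at most the numerical dimension $\nu(L)$; see Remark \ref{nef}. The nef case with $k=2$ is the theorem of Demailly and Peternell [DP03, Theorem 0.1], and the nef case with arbitrary $k$ is the range of vanishing expected there. The point of Theorem \ref{main} is that nefness can be dispensed with. Nothing is required on subvarieties of codimension $\ge k$, and $L$ need not be pseudo-effective. On the other hand, the conclusion can fail when a single one of the inequalities (a) fails (Example \ref{sharp}).

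The method of [DP03] was developed further by Eckl [Ec03] and Cao [Ca14]. Together with the strong openness theorem [GZ15], Cao's work gives a vanishing theorem for $K_X\otimes L\otimes\cI(h)$, where $h$ is a singular metric of semipositive curvature, in a range governed by the numerical dimension of $h$. See [MQZ26] for a version with higher direct images. The result closest to ours is due to Wu [Wu20, Theorem B]. He obtains the vanishing for $q\ge n-1$ on a manifold when $L$ is nef in codimension $1$, has non-zero positive product $\langle L^2\rangle$, and is numerically equivalent to an effective integral divisor. Theorem \ref{main} removes the last assumption, replaces the positive product by the cup product, and covers every codimension.

\begin{corollary}\label{codim}
Let $L$ be a pseudo-effective line bundle on a connected compact K\"ahler manifold $X$ of dimension $n$. If $L$ is nef in codimension $k-1$ and $c_1(L)^k\ne0$ in $H^{2k}(X,\mathbb R)$, then $H^q(X,K_X+L)=0$ for $q\ge n-k+1$.
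\end{corollary}

When $X$ is a projective manifold and $\omega$ a hyperplane class, the usual argument is to restrict to a general linear section $Y$ of dimension $k$ and to apply [Ka82, Vi82]. This requires $L|_Y$ to be nef and big. Condition (a) tests $L$ only on those subvarieties of $Y$ which are cut out by subvarieties of $X$, so this argument does not give Theorem \ref{main}, which appears to be new in the projective case too.

We now describe the proof. A real $(1,1)$-form $\chi$ is called \emph{$k$-positive} if $\chi^j\wedge\omega^{n-j}>0$ for $1\le j\le k$. Any $n-k+1$ eigenvalues of such a form have a positive sum, and this is what the Bochner formula requires in degrees $q>n-k$. The link with (a) is the following criterion, which is proved in Section 3 on arbitrary compact K\"ahler spaces.

\begin{theorem}\label{NMintro}
A real $(1,1)$-class $\alpha$ on a compact K\"ahler manifold $(X,\omega)$ of dimension $n$ contains a smooth $k$-positive form if and only if
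\[
(\alpha+t\omega)^{k-\codim V}\cdot\omega^{n-k}\cdot V>0
\]
for all $t\ge0$ and all irreducible analytic subsets $V$ of codimension $<k$.
\end{theorem}

For $k=n$ this is the theorem of Demailly and P\u aun [DPa04], whose induction on subvarieties we follow. Numerical criteria for Hessian type equations were proposed by Sz\'ekelyhidi [Sz18] and Murakami [Mu24]. For the $J$-equation and related equations such criteria were proved by G.~Chen [Ch21], Datar--Pingali [DaP21] and Song [So20]. We need Theorem \ref{NMintro} on singular spaces and give a complete proof, without claiming priority for the smooth case.

By Theorem \ref{NMintro}, condition (a) means that $c_1(L)$ is a limit of $k$-positive classes. Condition (b) has to supply strict positivity, at the price of singularities. We obtain it in Section 2 by the duality method which Chiose [Chi16] and Popovici [Po16] used for the Monge--Amp\`ere equation. There is an obstacle: limits of solutions of the $k$-Hessian equation need not be quasi-plurisubharmonic, and their poles can be far too strong for $L^2$ methods. We therefore solve the $n$-Hessian equation on $X\times T$, where $T$ is a torus of dimension $n-k$. The solutions are invariant under $T$, and this forces their complex Hessians on $X$ to be uniformly bounded below.

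In Section 4 we combine the two kinds of metrics, giving the singular one a small weight as in [DP03, \S3], and apply the Bochner technique. This yields a more general statement with multiplier ideals, Theorem \ref{general}. Section 5 contains special cases and examples.

Two questions are left open. We do not know whether $\omega^{n-k}$ can be replaced by a product of different K\"ahler classes, nor whether (b) can be weakened to $c_1(L)^k\ne0$ in general, as it can in Corollary \ref{codim}.

\section{Preliminaries}

\begin{notation}
Complex spaces are reduced. Smooth functions and forms on a complex space $X$ are locally restrictions of smooth functions and forms under an embedding in some $\mathbb C^m$, and a K\"ahler form is locally the restriction of a K\"ahler form. Such forms can be pulled back to any manifold mapping holomorphically to $X$, and inequalities between them are understood after pull-back. A \emph{closed form} will mean a smooth closed real $(1,1)$-form. Intersection numbers are integrals of closed forms over subvarieties. We put $dd^c=\frac{i}{2\pi}\partial\dbar$ and normalize curvature so that $\Theta_{he^{-\varphi}}=\Theta_h+dd^c\varphi$. The $j$-th elementary symmetric function is denoted by $\sigma_j$.
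\end{notation}

When passing to subvarieties it is convenient to keep $N=n-k$ fixed rather than $k$. So we fix an integer $N\ge0$.

\begin{definition}
Let $(F,\omega)$ be a hermitian vector space of dimension $p$. A hermitian form $\chi$ on $F$, with eigenvalues $\lambda_1\le\dots\le\lambda_p$, is \emph{admissible} if $\sigma_j(\lambda)>0$ for $1\le j\le p-N$. We then also call the vector $\lambda$ admissible. There is no condition if $p\le N$.
\end{definition}

The following facts are classical [G\aa59, CNS85]. For $p>N$ the admissible forms make up an open convex cone. This cone is stable under addition of semipositive forms, and $\sigma_{p-N}$ vanishes on its boundary. Deleting an entry from an admissible vector gives an admissible vector.

\begin{lemma}\label{linear}
{\rm(1)} The restriction of an admissible form to a subspace is admissible. In particular $\lambda_1+\dots+\lambda_q>0$ for $N<q\le p$.

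{\rm(2)} If $\beta\ge0$ and $\chi$ is admissible on $\ker\beta$, then $\chi+C\beta$ is admissible for all large $C$.

{\rm(3)} Let $(1+\eta)^{-1}\omega\le\omega'\le(1+\eta)\omega$ and $A\ge0$. If $\chi\ge-A\omega'$ and $\chi$ is admissible with respect to $\omega'$, then $\chi+2\eta A\omega$ is admissible with respect to $\omega$.
\end{lemma}

\begin{proof}
Let $\xi$ be a linear form of norm $1$ with kernel $H$, and let $\xi_i$ be its coefficients in an orthonormal eigenbasis of $\chi$. Then
\[
\sigma_j(\chi+C|\xi|^2)=\sigma_j(\chi)+C\sigma_{j-1}(\chi|_H),\qquad
\sigma_{j-1}(\chi|_H)=\sum_i|\xi_i|^2\sigma_{j-1}(\lambda_1,\dots,\widehat{\lambda_i},\dots,\lambda_p).
\]
The second formula gives (1). The first, applied along a flag from $\ker\beta$ to $F$, gives a form $\beta'\ge0$ vanishing on $\ker\beta$ such that $\chi+\beta'$ is admissible. Since $\beta'\le C\beta$ for large $C$, we get (2).

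In (3), let $\lambda'$ be the eigenvalues with respect to $\omega'$. By the minimax principle $\lambda_i=s_i\lambda'_i$ with $(1+\eta)^{-1}\le s_i\le1+\eta$. Hence $\lambda_i+2\eta A\ge(1+\eta)^{-1}\lambda_i'$.
\end{proof}

\begin{definition}
A smooth real $(1,1)$-form $\chi$ on a K\"ahler space $(X,\omega)$ is \emph{admissible} if every point has a neighborhood $U$ such that, for some $\eps>0$, the form $\chi-\eps\omega$ is admissible on the tangent spaces of all locally closed complex submanifolds of $U$.
\end{definition}

This property passes to subspaces. On a manifold of dimension $n$ it is just $(n-N)$-positivity, by Lemma \ref{linear}(1).

We use the regularized maximum $\varphi$ of finitely many smooth functions $\varphi_i$, with a parameter $\eta>0$ [De12, I.5.18]. It is smooth, lies between $\max\varphi_i$ and $\max\varphi_i+\eta$, and does not depend on those $\varphi_i$ which are more than $2\eta$ below the maximum. At each point $dd^c\varphi$ dominates a convex combination of the remaining $dd^c\varphi_i$. So regularized maxima preserve admissibility, as well as lower bounds for the complex Hessian.

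\begin{notation}\label{res}
Let $(X,\omega)$ be an irreducible compact K\"ahler space and $S\ne X$ an analytic subset containing $\Sing X$. By Hironaka's theorem there is a composition of blow-ups $\pi:\tX\to X$, with $\tX$ smooth, which is an isomorphism over $X\setminus S$, and there is an effective divisor $E$ with support $\pi^{-1}(S)$ such that $-E$ is $\pi$-ample. We omit $\pi^*$ for forms and functions. For a suitable metric on $\mathcal O(E)$ and small $a>0$, the function $\gamma=a\log|s_E|^2$ satisfies
\[
\gamma\le-1,\qquad \omega+dd^c\gamma=\tw+a[E],
\]
where $\tw$ is a K\"ahler form on $\tX$. The differential of $\pi$ is injective outside $E$. The Nullstellensatz, applied to its maximal minors, therefore gives $M>0$ with
\[
\omega\ge e^{M\gamma}\,\tw .
\]
\end{notation}

Finally we recall the solution of the complex Hessian equation. It is due to Dinew and Ko\l odziej [DK17] when $\theta=\omega$, and to Sz\'ekelyhidi [Sz18] and Zhang [Zh17] in general.

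\begin{theorem}\label{hessian}
Let $(Y,\omega)$ be a connected compact K\"ahler manifold, $1\le m\le\dim Y$, $\theta$ an $m$-positive closed form, and $f>0$ a smooth function. There is a smooth function $\psi$, unique up to a constant, such that $\theta+dd^c\psi$ is $m$-positive and $\sigma_m(\theta+dd^c\psi)$ is a constant multiple of $f$.
\end{theorem}

\section{A Morse type inequality for admissible classes}

In this section $(X,\omega)$ is an irreducible compact K\"ahler space of dimension $n>N$, and $k=n-N$.

\begin{definition}\label{almost}
A closed form $\theta$ is \emph{almost admissible} if there are a constant $A$, smooth functions $\psi_j$ on $X$, and measurable sets $B_j\subset X\reg$ with volume tending to $0$, such that
\[
dd^c\psi_j\ge-A\omega\ \text{ on } X,\qquad \theta+dd^c\psi_j\ \text{ is admissible at each point of } X\reg\setminus B_j .
\]
\end{definition}

This property is unchanged if we add to $\theta$ the $dd^c$ of a smooth function. It is essential that $A$ does not depend on $j$. After normalizing $\sup\psi_j=0$ and passing to a subsequence, we can and will assume that $\psi_j$ converges on $\tX$, in $L^1$ and almost everywhere, to a quasi-plurisubharmonic function $\Psi\le0$. We also assume that $B_j$ has volume at most $2^{-j}$.

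\begin{theorem}\label{morse}
Let $\theta$ be an admissible closed form on $X$. Then $\theta-t\omega$ is almost admissible whenever
\[
0<t<\frac{\theta^k\cdot\omega^{n-k}}{k\;\theta^{k-1}\cdot\omega^{n-k+1}} .
\]
\end{theorem}

For the proof we truncate the admissible cone. Let $C>0$. A hermitian form $\chi$ on an $n$-dimensional space $F$ is called \emph{$C$-admissible} if the form $\chi\oplus C\,\mathrm{Id}$ on $F\oplus\mathbb C^N$ is admissible, that is, $n$-positive. These forms make up an open convex set. By Lemma \ref{linear}(1) they are admissible and satisfy
\[
\chi>-NC\omega .
\]
Put
\[
P(\chi)=C^{-N}\sigma_n(\chi\oplus C\,\mathrm{Id})=\sum_{i=0}^N\binom Ni C^{-i}\sigma_{k+i}(\chi),\qquad
P'(\chi)=\frac{d}{ds}\Big|_{s=0}P(\chi+s\omega),
\]
and let $\rho(\chi)$ be the supremum of the numbers $s$ such that $\chi-s\omega$ is $C$-admissible. The function $\rho$ is finite and concave.

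Let $\chi$ be $C$-admissible. The function $s\mapsto P(\chi-s\omega)$ vanishes at $s=\rho(\chi)>0$. It is convex on $[0,\rho(\chi)]$, because its second derivative is a sum of values of $\sigma_{n-2}$ on vectors obtained from an admissible vector in $\mathbb R^{n+N}$ by deleting two entries. Consequently
\begin{equation}\label{newton}
0<P(\chi)\le\rho(\chi)\,P'(\chi).
\end{equation}

\begin{lemma}\label{dual}
Assume that $X$ is smooth and that the closed form $\theta$ is $C$-admissible at every point. Put $I=\int_XP(\theta)\,\omega^n$ and $I'=\int_XP'(\theta)\,\omega^n$, and let $t<I/I'$. For every $v>0$ there is a smooth function $\psi$ such that $\theta+dd^c\psi\ge-NC\omega$ everywhere, and $\theta-t\omega+dd^c\psi$ is admissible outside a set of volume at most $v$.
\end{lemma}

\begin{proof}
All integrals are taken with respect to $\omega^n$, and we may assume $v<\int_X\omega^n$. The numbers $I$ and $I'$ are linear combinations of intersection numbers, so they depend only on the class of $\theta$. Let $\mathcal P$ be the convex set of smooth functions $\psi$ such that $\theta_\psi=\theta+dd^c\psi$ is everywhere $C$-admissible. Let
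\[
\mathcal M=\Big\{\mu\in L^\infty(X):\ 0\le\mu\le1/v,\ \int\mu=1\Big\}.
\]
This set is convex and weak-$*$ compact.

We first show that for each $\mu\in\mathcal M$ there is $\psi\in\mathcal P$ with $\int\rho(\theta_\psi)\mu>t$. Let $f>0$ be smooth with $\int f=1$, and let $(T,\omega_T)$ be a flat complex torus of dimension $N$. On $(X\times T,\omega+\omega_T)$ the form $\theta+C\omega_T$ is $n$-positive. Apply Theorem \ref{hessian} to this form, with $m=n$ and the function $f$. By uniqueness, the solution with mean value zero is invariant under the translations of $T$. It is therefore a function $\psi\in\mathcal P$, and $P(\theta_\psi)=If$. By the Cauchy--Schwarz inequality and \eqref{newton},
\[
\Big(\int\sqrt{f\mu}\Big)^2\le\int\rho(\theta_\psi)\mu\cdot\int\frac{f}{\rho(\theta_\psi)}\le\frac{I'}{I}\int\rho(\theta_\psi)\mu .
\]
The left hand side tends to $1$ when $f\to\mu$ in $L^1$. This proves the assertion.

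By compactness, finitely many $\psi_1,\dots,\psi_l\in\mathcal P$ suffice for all $\mu\in\mathcal M$. So the image of $\mathcal M$ under $\mu\mapsto\big(\int\rho(\theta_{\psi_i})\mu\big)_i$ is a compact convex subset of $\mathbb R^l$ disjoint from $(-\infty,t]^l$. A separating hyperplane provides $s_i\ge0$ with $\sum s_i=1$ and $\sum s_i\int\rho(\theta_{\psi_i})\mu>t$ for all $\mu\in\mathcal M$. Put $\psi=\sum s_i\psi_i\in\mathcal P$. Since $\rho$ is concave,
\[
\int\rho(\theta_\psi)\mu>t\qquad\text{for all }\mu\in\mathcal M .
\]
If the set $\{\rho(\theta_\psi)\le t\}$ had volume $\ge v$, its normalized characteristic function would belong to $\mathcal M$ and violate this inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{morse}]
Choose $t'>t$ which still satisfies the inequality of the theorem. We use \ref{res} with $S=\Sing X$, and for $\eta>0$ we consider on $\tX$ the forms
\[
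\omega_\eta=\omega+\eta\tw,\qquad\theta_\eta=\theta+C\eta\tw .
\]
On $X\reg$ the eigenvalue vectors $\lambda$ of $\theta$ stay in a compact subset of the admissible cone. By Lemma \ref{linear}(2) the same is true of the vectors $(\lambda,C,\dots,C)\in\mathbb R^{2n+N}$ when $C$ is large. For a tangent space $F$ of $X\reg$, the pair $(\theta_\eta,\omega_\eta)$ is the restriction of $(\theta\oplus C\eta\tw,\ \omega\oplus\eta\tw)$ to the diagonal of $F\oplus F$. By Lemma \ref{linear}(1) and compactness of Grassmannians, the eigenvalues of $\theta_\eta$ with respect to $\omega_\eta$ stay in a compact set of $C$-admissible vectors. By continuity, $\theta_\eta$ is $C$-admissible on all of $(\tX,\omega_\eta)$.

Consider the quotient $I/I'$ for $(\theta_\eta,\omega_\eta)$. If we let first $\eta\to0$ and then $C\to\infty$, it tends to
\[
\frac{\binom nk\,\theta^k\cdot\omega^{n-k}}{(n-k+1)\binom n{k-1}\,\theta^{k-1}\cdot\omega^{n-k+1}}
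=\frac{\theta^k\cdot\omega^{n-k}}{k\;\theta^{k-1}\cdot\omega^{n-k+1}}.
\]
We may thus fix $C$ so that $I/I'>t'$ for all small $\eta$. Lemma \ref{dual} gives a smooth function $\psi$ on $\tX$ such that $\xi=\theta_\eta+dd^c\psi\ge-NC\omega_\eta$, and $\xi-t'\omega_\eta$ is admissible with respect to $\omega_\eta$ outside a set $B$ of volume at most $\eta$.

Put $\psi'=\psi+(N+1)C\eta\gamma$. On $X\reg$ we have
\[
\theta+dd^c\psi'=\xi+NC\eta\tw-(N+1)C\eta\,\omega\ \ge\ -\big(NC+(N+1)C\eta\big)\omega .
\]
Hence $dd^c\psi'\ge-A\omega$, with $A>0$ independent of $\eta\le1$. Moreover
\[
\theta-t\omega+dd^c\psi'\ge(\xi-t'\omega_\eta)+\big(t'-t-(N+1)C\eta\big)\omega .
\]
On a given compact set $K\subset X\reg$ the metrics $\omega_\eta$ converge uniformly to $\omega$, and $\xi-t'\omega_\eta\ge-(NC+t')\omega_\eta$. By Lemma \ref{linear}(3), the form $\theta-t\omega+dd^c\psi'$ is admissible on $K\setminus B$ when $\eta$ is small.

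Finally, replace $\psi'$ by its regularized maximum with a constant so negative that nothing changes near $K$. The new function is constant near $\Sing X$, hence smooth on $X$, and its $dd^c$ is still $\ge-A\omega$. We conclude by letting $K$ exhaust $X\reg$ and $\eta$ tend to $0$.
\end{proof}

\section{A Nakai--Moishezon criterion}

The following statement contains Theorem \ref{NMintro}.

\begin{theorem}\label{NM}
Let $\theta$ be a closed form on a compact K\"ahler space $(X,\omega)$. There is a smooth function $\varphi$ such that $\theta+dd^c\varphi$ is admissible if and only if
\[
(\theta+t\omega)^{p-N}\cdot\omega^N\cdot V>0
\]
for all $t\ge0$ and all irreducible analytic subsets $V$ of dimension $p>N$.
\end{theorem}

We need an extension lemma and a smoothing result.

\begin{lemma}\label{extend}
Let $S\subset Z\subset X$ be analytic subsets with $Z\setminus S$ smooth. Let $\chi$ be a closed form on $X$ which is admissible on a neighborhood $U$ of $S$, and whose restriction to $Z\setminus S$ is admissible. Then there is a smooth function $g$ on $X$ such that $\chi+dd^cg$ is admissible on a neighborhood of $Z$.
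\end{lemma}

\begin{proof}
Let $g_0=\sum\tau_i^2|f_i|^2$, where $(\tau_i)$ is a partition of unity and the tuples $f_i$ generate the ideal of $Z$ locally. Near a point of $Z$, embed $X$ in $\mathbb C^m$ and extend $\omega$, $\chi$, $\tau_i$ and $f_i$. Add to the resulting extension of $g_0$ the squared moduli of generators of the ideal of $X$. For this extension, $dd^cg_0$ is semipositive at the points of $Z$, and its kernel at a point of $Z\setminus S$ is the tangent space of $Z$.

By Lemma \ref{linear}(2) and compactness of $Z\setminus U$, there is $C$ such that $\chi+C\,dd^cg_0$ is admissible on the ambient space at all points of $Z\setminus U$. It is then admissible on $X$ near these points. Near a point of $Z\cap U$ it is admissible as well, since $C\,dd^cg_0\ge-\eps\omega$ on a sufficiently small neighborhood, for any given $\eps>0$.
\end{proof}

The proof of the next proposition adapts the gluing method of B\l ocki--Ko\l odziej [BK07], in the form given to it by G.~Chen [Ch21].

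\begin{proposition}\label{smooth}
Let $(V,\omega)$ be an irreducible compact K\"ahler space of dimension $>N$, and let $S\neq V$ be an analytic subset containing $\Sing V$. Assume that $\theta-2c\omega$ is almost admissible for some $c>0$. Then there is an analytic subset $W$, with $S\subset W\ne V$, having the following property. If $\varphi$ is a smooth function on $V$ and $\theta+dd^c\varphi$ is admissible near $W$, then there is a smooth function $\psi$, equal to $\varphi$ near $S$, such that $\theta+dd^c\psi$ is admissible on $V$.
\end{proposition}

\begin{proof}
Take $\pi:\widetilde V\to V$, $E$, $\gamma$, $\tw$, $M$ as in \ref{res}, and take $\psi_j$, $B_j$, $\Psi$ as in \ref{almost} for the form $\theta-2c\omega$. Put
\[
u=\Psi+c\gamma,\qquad \Xi=\theta-2c\omega+dd^c\Psi .
\]
The function $u$ is quasi-plurisubharmonic on $\widetilde V$, we have $u\le-c$, and
\begin{equation}\label{ddcu}
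\theta+dd^cu\ge\Xi+c\omega+c\tw .
\end{equation}

\emph{Step 1: local regularizations.} Choose finitely many coordinate balls $U_i''\Subset U_i'\Subset U_i$ such that the $U_i''$ cover $\widetilde V$. Let $\kappa_r$ be the rescalings of a radial smoothing kernel, with $\kappa_r$ supported in the shell $r/2\le|z|\le r$. For small $r$ put $u_{i,r}=u*\kappa_r$ near $\overline{U_i'}$, using the coordinates of $U_i$. Let $m(x,r)$ be the supremum of $u$ on the $\tw$-ball of center $x$ and radius $r$, and put
\[
\nu_r(x)=m(x,r)/\log r>0 .
\]
As $r\to0$ this tends to the Lelong number $\nu(u,x)$. We claim that there is a constant $K>0$ such that, for all small $r$,
\begin{equation}\label{compare}
|u_{i,r}(x)-m(x,r)|\le K\nu_r(x),\qquad x\in\overline{U_i'} .
\end{equation}

To see this, choose $A$ so that $u_x(z)=u(z)+A|z-x|^2$ is plurisubharmonic in $z$, and let $m_i(x,s)$ be its supremum on $|z-x|\le s$, for $s$ up to a fixed radius $R$. This is a convex increasing function of $\log s$, and it is at most $-c/2$ for small $s$. For fixed $\ell\ge4$, convexity gives
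\[
D:=m_i(x,\ell r)-m_i(x,r/\ell)=O\big(|m_i(x,r/\ell)|/|\log r|\big).
\]
If $\ell$ is large, comparison of balls shows that $m(x,r)$ differs from $m_i(x,r)$ by at most $D+O(r^2)$. The function $m_i(x,r)-u_x$ is nonnegative and superharmonic on $|z-x|\le r$, and it is at most $D$ at some point of $|z-x|\le r/4$. By Poisson's inequality its mean values on the spheres of radii between $r/2$ and $r$ are $O(D)$. So $u_{i,r}(x)$ differs from $m_i(x,r)$ by $O(D+r^2)$. These estimates are uniform in $x$, and they imply \eqref{compare}.

The continuous functions $\big(m_i(x,R)-m_i(x,r)\big)/\log(R/r)$ decrease to $\nu(u,x)$ as $r\to0$, and their difference from $\nu_r(x)$ tends to $0$ uniformly. Dini's argument shows that, for any $b>0$,
\begin{equation}\label{dini}
\nu(u,\cdot)<b\ \text{ on a compact set}\quad\Longrightarrow\quad\nu_r<b\ \text{ on this set for all small } r .
\end{equation}

\emph{Step 2: choice of $W$.} Fix smooth functions $0\le\tau_i\le1$ with compact support in $U_i'$ and equal to $1$ on $U_i''$. Choose $b>0$ so small that
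\[
9Kb\,dd^c\tau_i\ge-c\tw,\qquad 8bM\le c,\qquad \nu_r\ge4b\ \text{ on $E$ for all small } r .
\]
The last condition can be met because $u\le c\gamma$ and $\gamma$ has logarithmic poles along $E$. By Siu's theorem [Si74] and Remmert's theorem,
\[
W=\pi\big(\{x:\nu(u,x)\ge b\}\big)
\]
is a proper analytic subset of $V$. It contains $S$. Put $w_i=u_{i,r}+9Kb\,\tau_i$.

\emph{Step 3: for small $r$, the form $\theta+dd^cw_i$ is admissible at every $x\in U_i'$ with $\nu_r(x)<4b$.} At such a point there is $y$ within distance $r$ of $x$ with $c\gamma(y)\ge u(y)>4b\log r$. Hence $\omega\ge r^{1/2}\,\tw$ at $y$. The coefficients of $\omega$ are Lipschitz, so in the chart $U_i$ we get
\begin{equation}\label{vary}
r\,\tw(x)\le O(r^{1/2})\,\omega(x),\qquad \pm\big(\omega(z)-\omega(x)\big)\le O(r^{1/2})\,\omega(x)\quad\text{for }|z-x|\le r,
\end{equation}
with uniform constants.

The current $\Xi$ is the weak limit of the measurable forms
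\[
\Xi_j=\theta-2c\omega+dd^c\psi_j+A'\mathbf 1_{B_j}\omega .
\]
For a large constant $A'$, these forms are $\ge-A'\omega$ and are admissible at every point outside $E$. By \eqref{vary} and Lemma \ref{linear}(3), the form $\Xi_j(z)+\frac c2\omega(x)$ is admissible with respect to $\omega(x)$ for almost all $z$ with $|z-x|\le r$. We average in $z$ and let $j\to\infty$. This shows that $\Xi*\kappa_r+\frac c2\omega$ lies in the closure of the admissible cone at $x$. On the other hand, convolution of \eqref{ddcu} gives at $x$
\[
\theta+dd^cw_i\ \ge\ \Xi*\kappa_r+c\omega-O(r)\,\tw\ \ge\ \Big(\Xi*\kappa_r+\frac c2\omega\Big)+\frac c4\omega ,
\]
and Step 3 follows.

\emph{Step 4: gluing.} Let $\varphi$ be as in the statement, and let $G\subset\widetilde V$ be the inverse image of an open neighborhood of $W$ on which $\theta+dd^c\varphi$ is admissible. Put $w_0=\varphi+3b\log r$, where $0$ is a new index. By \eqref{dini} we have $\nu_r<b$ outside $G$ for small $r$. For such $r$, decreased further if necessary, \eqref{compare} has the following consequences.
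\begin{itemize}
\item[(i)] If $x\in\partial G\cap U_i'$, then $w_i(x)\ge b\log r-Kb>w_0(x)+1$.
\item[(ii)] If $x\in\overline{U_i'}$ and $\nu_r(x)\ge4b$, then $x\in G$ and $w_i(x)\le4b(\log r+K)+9Kb<w_0(x)-1$.
\item[(iii)] If $x\in\partial U_i'\cap U_l''$ and $\nu_r(x)<4b$, then $w_l(x)\ge w_i(x)+Kb$.
\end{itemize}
Let $w$ be the regularized maximum, with parameter less than $\frac12\min(1,Kb)$, of the functions $w_0$ on $G$ and $w_i$ on $U_i'$. By (i)--(iii), none of these functions contributes near the boundary of its domain, so $w$ is smooth on $\widetilde V$. By (ii), we have $w=w_0$ near $E$, and the other $w_i$ contribute only where $\nu_r<4b$. By Step 3, $\theta+dd^cw$ is admissible outside $E$. Thus $\psi=w-3b\log r$ descends to $V$ and has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{NM}]
Write $\theta_t=\theta+t\omega$. If $\theta+dd^c\varphi$ is admissible, then $(\theta_t+dd^c\varphi)^{p-N}\wedge\omega^N>0$ on $V\reg$. So the condition is necessary.

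For the converse we prove, by induction on $p=\dim Z$, that for every analytic subset $Z\subset X$ there is a smooth function $\varphi$ on $X$ with $\theta+dd^c\varphi$ admissible near $Z$. The induction starts with $Z=\emptyset$. Let $S$ be the union of $\Sing Z$ and of the components of $Z$ of dimension $<p$. If $p\le N$, every form is admissible on $Z\setminus S$, and we conclude by the induction hypothesis for $S$ and Lemma \ref{extend}.

Let $p>N$. Denote by $J$ the set of $t\ge0$ such that $\theta_t+dd^c\varphi$ is admissible near $Z$ for some $\varphi$. This is a non-empty interval, unbounded above. Let $t_0=\inf J$. For a $p$-dimensional component $V$ of $Z$ and $t_0<t\le t_0+1$, consider
\[
\frac{\theta_t^{\,p-N}\cdot\omega^N\cdot V}{(p-N)\,\theta_t^{\,p-N-1}\cdot\omega^{N+1}\cdot V}.
\]
The denominator is positive and bounded. The numerator has a positive lower bound, by hypothesis. Hence there is $c\in(0,1]$ such that all these quotients exceed $4c$. Theorem \ref{morse}, applied to an admissible representative of $\theta_{t_0+c}$, shows that $\theta_{t_0-3c}$ is almost admissible on each $V$. Put $t_1=\max(t_0-c,0)$. Then $\theta_{t_1}-2c\omega$ is almost admissible on each $V$ too.

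Let $W_V$ be the set given by Proposition \ref{smooth} for $V$, $S\cap V$ and $\theta_{t_1}$. The set $S\cup\bigcup_VW_V$ has dimension $<p$. By induction there is $\varphi$ such that $\theta+dd^c\varphi$, and hence $\theta_{t_1}+dd^c\varphi$, is admissible near this set. Proposition \ref{smooth} now gives a function $\psi_V$ on each $V$. The manifold $Z\setminus S$ is the disjoint union of the $V\setminus S$, and the differences $\psi_V-\varphi$ define a smooth function on it with compact support. Extend this function to a smooth function $g$ on $X$ vanishing near $S$. Lemma \ref{extend} applies to $\theta_{t_1}+dd^c(\varphi+g)$ and yields $t_1\in J$. This forces $t_0=0$, so $0=t_1\in J$.
\end{proof}

\section{The vanishing theorem}

We now prove Theorem \ref{main} in a form which allows a singular metric. As usual, $\cI(h)$ is the sheaf of holomorphic functions which are locally square integrable against the weights of $h$.

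\begin{theorem}\label{general}
Let $(X,\omega)$ be an irreducible compact K\"ahler space of dimension $n$, and let $\pi:\tX\to X$ be as in \ref{res}. Let $\theta$ be a closed form on $X$ satisfying conditions {\rm(a)} and {\rm(b)} of Theorem \ref{main}, with $\theta$ in place of $L$. Let $(L,h)$ be a line bundle on $\tX$ with a singular metric such that $\Theta_h\ge\theta$ as currents. Then
\[
H^q\big(X,\pi_*(K_{\tX}\otimes L\otimes\cI(h))\big)=0\qquad\text{for } q\ge n-k+1 .
\]
\end{theorem}

We use two known results about a metric $h$ with $\Theta_h\ge\theta$ on the compact manifold $\tX$.
\begin{itemize}
\item \emph{Strong openness} [GZ15]: if $u$ is quasi-plurisubharmonic, then $\cI(he^{-\delta u})=\cI(h)$ for all small $\delta>0$.
\item \emph{Equisingular approximation} [DPS01, Theorem 2.3]: for every $\eps>0$ there is a metric $h'\le h$, smooth outside a proper analytic subset, with $\cI(h')=\cI(h)$ and $\Theta_{h'}\ge\theta-\eps\tw$.
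\end{itemize}
The passage to the limit at the end of the proof is in the spirit of [De82, \S5].

\begin{proof}
Put $N=n-k$ and fix $q$ with $N<q\le n$. Write $\mathcal F$ for the coherent sheaf in the statement.

\emph{Step 1: the metrics on $L$.} By (a), for $t>0$ and for $V$ of dimension $p>N$ we have
\[
(\theta+t\omega)^{p-N}\cdot\omega^N\cdot V\ge t^{p-N}\,\omega^p\cdot V>0 .
\]
By Theorem \ref{NM}, for every $\eps>0$ there is a smooth function $\varphi_\eps$ such that $\theta+\eps\omega+dd^c\varphi_\eps$ is admissible. By (b), the quotient in Theorem \ref{morse} for these forms stays bounded away from $0$ as $\eps\to0$. Hence $\theta-c\omega$ is almost admissible for some $c\in(0,1)$. Let $\psi_j$, $B_j$, $\Psi$ be as in \ref{almost} for this form.

Choose $\delta\in(0,1)$ with $\cI(he^{-\delta(\Psi+\gamma)})=\cI(h)$, and then put $\eps=\delta c/4$. Let $h'$ be an equisingular approximation for this $\eps$, and define
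\[
g=h'\exp\big(-\eps\gamma-(1-\delta)\varphi_\eps\big).
\]
Up to constant factors, both $g$ and $ge^{-\delta\Psi}$ lie between $h'$ and $he^{-\delta(\Psi+\gamma)}$. Thus
\begin{equation}\label{ideals}
\cI(g)=\cI(ge^{-\delta\Psi})=\cI(h).
\end{equation}
Let $Z\supset E$ be a proper analytic subset outside which $h'$ is smooth. We regard $Y=\tX\setminus Z$ as an open subset of $X\reg$. For a smooth function $\psi$ we have on $Y$
\[
\Theta_{ge^{-\delta\psi}}\ge(1-\delta)(\theta+\eps\omega+dd^c\varphi_\eps)+\delta(\theta-c\omega+dd^c\psi)+2\eps\omega .
\]
Using Lemma \ref{linear}(1), we obtain a constant $A'>0$ with the following property.
\begin{itemize}
\item[$(*)$] Let $\psi$ be a regularized maximum of $\psi_j,\dots,\psi_l$, where $l\ge j$. Then $\Theta_{ge^{-\delta\psi}}\ge-A'\omega$ on $Y$. Outside $\bigcup_{i\ge j}B_i$, which has volume at most $2^{1-j}$, the mean of the $q$ smallest eigenvalues of this form exceeds $2\eps$.
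\end{itemize}

\emph{Step 2: cohomology and $L^2$ forms.} Add to $\gamma$ a negative constant and a small multiple of a quasi-plurisubharmonic function with logarithmic poles along $Z$. We get a smooth function $\zeta\le-e$ on $Y$ which tends to $-\infty$ along $Z$ and satisfies $dd^c\zeta\ge-\omega$. Then
\[
\hw:=2\omega+dd^c\frac1{\log(-\zeta)}\ \ge\ \omega+\frac{i}{2\pi}\,\frac{\partial\zeta\wedge\dbar\zeta}{\zeta^2\log^2(-\zeta)} .
\]
This K\"ahler metric on $Y$ is complete, because the exhaustion function $\log\log(-\zeta)$ has bounded gradient. It has bounded potentials locally on $X$.

Consider the sheaves on $X$ of $L$-valued $(n,\bullet)$-forms $u$ on $Y$ such that $u$ and $\dbar u$ are square integrable for $(\hw,g)$, locally on $X$. These sheaves are fine, and they form a resolution of $\mathcal F$. Indeed, square integrable holomorphic $n$-forms extend across $Z$, so by \eqref{ideals} the kernel in degree $0$ is $\mathcal F$. If $U\subset X$ is a small Stein open set, then $U\cap Y$ carries a complete K\"ahler metric, and a bounded change of the weight of $g$ makes its curvature $\ge\hw$ there. So exactness follows from the $L^2$ existence theorem [De82, Th\'eor\`eme 4.1].

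Let $\mathcal H$ be the Hilbert space of $(n,q)$-forms which are square integrable for $(\hw,g)$. We have shown that $H^q(X,\mathcal F)$ is the quotient of $\ker\dbar\subset\mathcal H$ by the range of the closed operator $\dbar$. This quotient has finite dimension, so the range is closed. Assume that there is a non-zero cohomology class. Its representatives form a closed affine subspace $\mathcal A\subset\mathcal H$ with $0\notin\mathcal A$.

Recall that for an $(n,q)$-form $u$ the density $|u|^2_{\omega'}\,dV_{\omega'}$ decreases when the metric $\omega'$ increases [De82, \S3]. Put
\[
m=\inf_{u\in\mathcal A}\int_Y|u|^2_{\omega,g}\,e^{-\delta\Psi}\,dV_\omega .
\]
The integral dominates the squared norm in $\mathcal H$, so $m>0$. Also $m<\infty$. To see this, represent the class by a \v Cech cocycle $(s_{i_0\dots i_q})$ on a finite Stein covering of $X$, and take a smooth partition of unity $(\tau_i)$ on $X$. Up to sign, the form
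\[
\sum\tau_{i_0}\,s_{i_0\dots i_q}\wedge\dbar\tau_{i_1}\wedge\dots\wedge\dbar\tau_{i_q}
\]
belongs to $\mathcal A$. Its integral is finite by \eqref{ideals}, since the $|\dbar\tau_i|_\omega$ are bounded.

\emph{Step 3: harmonic representatives.} For each $j$ choose $a_j\in\mathcal A$ whose integral is less than $m+1/j$. As $l\to\infty$, the bounded functions $\max(\psi_j,\dots,\psi_l)$ increase to a function which is $\ge\Psi$ almost everywhere. By dominated convergence there is $l=l(j)$ such that the regularized maximum $\psi_j'$ of $\psi_j,\dots,\psi_l$, with parameter $1/j$, satisfies
\[
\int_Y|a_j|^2_{\omega,g}\,e^{-\delta\psi_j'}\,dV_\omega<m+1/j .
\]
Note that $\psi_j'\le1$ and that $\psi_j'\to\Psi$ almost everywhere. Put
\[
g_j=ge^{-\delta\psi_j'},\qquad\omega_j=(1-\eta_j)\omega+\eta_j\hw,\qquad 0<\eta_j<1/j .
\]
The metric $\omega_j$ is complete, and $\omega\le\omega_j\le\hw$. Let $\Lambda_j$ be the mean of the $q$ smallest eigenvalues of $\Theta_{g_j}$ with respect to $\omega_j$. By $(*)$ we can take $\eta_j$ so small that
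\begin{equation}\label{eigen}
\Lambda_j\ge-A'\ \text{ on } Y,\qquad\Lambda_j\ge\eps\ \text{ outside a set $B_j'$ of $\omega$-volume at most } 2^{2-j}.
\end{equation}

Let $\|\cdot\|_j$ be the $L^2$ norm for $(\omega_j,g_j)$. It dominates a fixed positive multiple of the norm of $\mathcal H$. So there is an element $u_j\in\mathcal A$ of least norm $\|\cdot\|_j$, and
\[
\|u_j\|_j^2\le\|a_j\|_j^2<m+1/j .
\]
The form $u_j$ is $\dbar$-closed and orthogonal to the $\dbar$ of every compactly supported smooth form. It is therefore smooth and harmonic. For a cut-off function $\tau$ with compact support in $Y$, the Bochner--Kodaira inequality applied to $\tau u_j$ gives
\[
\int_Y\tau^2\Lambda_j\,|u_j|^2_{\omega_j,g_j}\,dV_{\omega_j}\le C_n\,\sup|d\tau|^2_{\omega_j}\,\|u_j\|_j^2 ,
\]
with a dimensional constant $C_n$. By completeness we can let $\tau$ increase to $1$ while $\sup|d\tau|_{\omega_j}\to0$. Since $\Lambda_j$ is bounded below, we get
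\begin{equation}\label{bochner}
\int_Y\Lambda_j\,|u_j|^2_{\omega_j,g_j}\,dV_{\omega_j}\le0 .
\end{equation}

\emph{Step 4: the forms $u_j$ do not concentrate on $B_j'$.} Let $R_j$ be the positive self-adjoint endomorphism of the bundle of $L$-valued $(n,q)$-forms on $Y$, for the metrics $(\omega,g)$, defined by
\[
|R_ju|^2_{\omega,g}\,dV_\omega=|u|^2_{\omega_j,g_j}\,dV_{\omega_j}.
\]
Put $v_j=R_ju_j$. In $L^2(\omega,g)$ we have $\|v_j\|^2<m+1/j$, so a subsequence converges weakly to some $v$. The endomorphisms $R_j^{-1}$ are uniformly bounded on compact subsets of $Y$, and they converge almost everywhere to $e^{\delta\Psi/2}\,\mathrm{Id}$. Hence $u_j\to u:=e^{\delta\Psi/2}v$ as currents on $Y$. The $u_j$ are bounded in $\mathcal H$ and $\mathcal A$ is weakly closed, so $u\in\mathcal A$. By the definition of $m$,
\[
\|v\|^2\ge m\ge\limsup\|v_j\|^2 .
\]
Thus $v_j\to v$ strongly, and $\|v\|^2=m$. In particular $\int_{B_j'}|v_j|^2dV_\omega\to0$. Now \eqref{eigen} and \eqref{bochner} give
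\[
0\ \ge\ \eps\|v_j\|^2-(A'+\eps)\int_{B_j'}|v_j|^2\,dV_\omega\ \longrightarrow\ \eps m>0 ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a smooth metric on $L$, with curvature $\theta$, and apply Theorem \ref{general} to its pull-back. We get $H^q(X,\pi_*K_{\tX}\otimes L)=0$ for $q>n-k$; the sheaf $\pi_*K_{\tX}$ does not depend on the desingularization. The inclusion $\pi_*K_{\tX}\subset K_X$ is an equality wherever $X$ has rational singularities. Under (c) its cokernel is supported in dimension $\le n-k$, so after twisting by $L$ it has no cohomology in degrees $q>n-k$. The long exact sequence gives the result.
\end{proof}

\section{Special cases and examples}

\begin{remark}\label{nef}
Let $L$ be nef on a connected normal compact K\"ahler space, in the sense that $\pi^*L$ is nef. For $V\subset X$ irreducible of dimension $p$, choose an irreducible $V'\subset\tX$ mapping onto $V$, with general fibers of dimension $e$. Integration along the fibers shows that $L^j\cdot\omega^{p-j}\cdot V$ is a positive multiple of $\pi^*L^j\cdot\omega^{p-j}\cdot\tw^{\,e}\cdot V'$, which is $\ge0$. So (a) holds for all $k$.

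The class of $\omega-\tw$ is effective, whence $L^k\cdot\omega^{n-k}\ge\pi^*L^k\cdot\tw^{\,n-k}$. Since $\pi^*L^k$ contains a closed positive current, (b) is equivalent to $\pi^*L^k\ne0$, that is, to $k\le\nu(L)$.
\end{remark}

A pseudo-effective class is \emph{nef in codimension $k-1$} if its non-nef locus, in the sense of Boucksom [Bo04], contains no analytic subset of codimension $<k$; see [Wu20].

\begin{proof}[Proof of Corollary \ref{codim}]
Fix a K\"ahler form $\omega$ and put $\alpha=c_1(L)$. By hypothesis, for every $\eps>0$ the class $\alpha+\eps\omega$ contains a closed positive current whose Lelong upper level sets all have codimension $\ge k$. By Demailly's regularization theorem [De92], the class $\alpha+2\eps\omega$ contains a closed positive current $T_\eps$ which is smooth outside one of these sets. By [De12, III, \S4], the product $T_\eps^j\wedge[V]$ is then a well defined closed positive current in the class $(\alpha+2\eps\omega)^j\cdot V$, whenever $j\le k-\codim V$. Letting $\eps\to0$ gives (a).

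A weak limit of the currents $T_\eps^k$ is a closed positive current in the non-zero class $\alpha^k$. Its mass $\alpha^k\cdot\omega^{n-k}$ is positive, which is (b).
\end{proof}

For their work on abundance, Demailly and Peternell needed a version of their theorem for $\mathbb Q$-line bundles on terminal threefolds [DP03, Proposition 4.3]. It extends as follows.

\begin{corollary}
Let $X$ be a connected normal compact K\"ahler space of dimension $n$ with log terminal singularities. Let $A$ be a reflexive sheaf of rank $1$ such that some reflexive power $A^{[m]}$, $m>0$, is a line bundle. If $A^{[m]}$ satisfies {\rm(a)} and {\rm(b)}, then $H^q\big(X,(K_X\otimes A)^{**}\big)=0$ for $q\ge n-k+1$.
\end{corollary}

\begin{proof}
Use \ref{res} with $S=\Sing X$, and put $L=(\pi^*A)^{**}\otimes\mathcal O(lE)$. For large $l$ we have $L^m=\pi^*A^{[m]}\otimes\mathcal O(G)$, with $G$ effective and supported on $E$. A smooth metric on $A^{[m]}$, with curvature $m\theta$, induces a singular metric $h$ on $L$ with $\Theta_h=\theta+\frac1m[G]$. The sheaf in Theorem \ref{general} consists of the sections of $K_X\otimes A$ over $X\reg$ which are square integrable locally on $X$. Every section $s$ has this property: in a local trivialization of $A^{[m]}$ the power $s^m$ is a pluricanonical form, and $|s^m|^{2/m}$ is locally integrable because $X$ is log terminal. So the sheaf is $(K_X\otimes A)^{**}$.
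\end{proof}

\begin{example}
Let $X=(\mathbb P^1)^3$, with the product of the Fubini--Study metrics, and let $L=\mathcal O(3,3,-1)$. This bundle is not pseudo-effective. Its curvature has eigenvalues $(-1,3,3)$, with $\sigma_1=5$ and $\sigma_2=3$, so (a) and (b) hold for $k=2$. Here $K_X+L=\mathcal O(1,1,-3)$ has non-zero cohomology in degree $1=n-k$. Thus the range in Theorem \ref{main} cannot be enlarged.
\end{example}

\begin{example}\label{sharp}
The subvarieties of codimension $k-1$ are really needed in (a). Let $2\le k\le n$ and $c=k-1$. Consider the bundle of one-dimensional quotients
\[
X=\mathbb P(\mathcal E)\longrightarrow\mathbb P^{n-c},\qquad\mathcal E=\mathcal O\oplus\mathcal O(1)^{\oplus c},
\]
with any K\"ahler form $\omega$. Let $\xi$ be the tautological class, $H$ the pull-back of a hyperplane, and $V_0$ the section defined by $\mathcal E\to\mathcal O$. The section $V_0$ has codimension $c$ and is the base locus of $|\xi-H|$. The free linear system $|\xi|$ contracts $V_0$ and embeds its complement. Put $L=a\xi-cH$ with $a$ large.

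If $V\ne V_0$ is irreducible of codimension $c$, then $L\cdot V=(a-c)\,\xi\cdot V+c\,(\xi-H)\cdot V$ is effective, so (a) holds for $V$. Since $X$ is toric, in codimension $<c$ it suffices to test (a) on the finitely many invariant subvarieties. For these we have $\xi^j\cdot\omega^{\dim V-j}\cdot V>0$, so the inequalities hold strictly when $a$ is large.

Thus (b) holds, and so does every inequality in (a) except the single one for $V_0$. But the direct image of $K_X+L$ is $S^{a-c-1}\mathcal E\otimes K_{\mathbb P^{n-c}}$, which has $K_{\mathbb P^{n-c}}$ as a direct summand, and the higher direct images vanish. Hence $H^{n-k+1}(X,K_X+L)\ne0$.
\end{example}

\end{document}
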